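# The Pólya–Szegő inequality on CD(K,N) spaces without coarea, localization or non-branching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mondino and Semola proved the sharp Pólya–Szegő inequality on essentially non-branching CD(K,N) spaces with $K>0$. We give a short proof from the definition of CD(K,N), in two independent parts. The first deduces the inequality from the Lévy–Gromov inequality by one comparison of difference quotients. The second proves the Lévy–Gromov inequality itself by a maximum principle for pairs of sets. Neither part uses non-branching, so both inequalities hold on all CD(K,N) spaces with $K>0$ and $1<N<\infty$.

## 1. Introduction

### The theorem

Let $(X,d,m)$ be a CD$(K,N)$ space with $K>0$, $1<N<\infty$, $m(X)=1$ and $\operatorname{supp}m=X$. Multiplying distances by $\sqrt{K/(N-1)}$, both in $X$ and in the model interval, we may assume $K=N-1$. Put $n=N-1$. The model space is $[0,\pi]$ with
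$$
h(s)=\frac{\sin^n s}{\int_0^\pi\sin^n},\qquad d\omega=h(s)\,ds,\qquad V(s)=\omega([0,s]).
$$
The *model radius* of a Borel set $A\subset X$ is $R(A)=V^{-1}(m(A))$. By symmetry, $R(X\setminus A)=\pi-R(A)$.

The *monotone rearrangement* of a Borel function $u:X\to\mathbb R$ is
$$
u^*(s)=\inf\{t: m(\{u>t\})<V(s)\},\qquad 0<s<\pi .
$$
Equivalently,
$$
u^*(s)\ge t\iff R(\{u\ge t\})\ge s. \tag{1}
$$
Thus $u^*$ is nonincreasing, and its distribution under $\omega$ is that of $u$ under $m$.

Fix $1<p<\infty$. As in [MS], $|\nabla u|$ is the slope of a Lipschitz function. The space $W^{1,p}$ consists of those $u\in L^p$ with finite relaxed energy
$$
\int|\nabla u|_w^p\,dm=\inf\Big\{\liminf_k\int|\nabla u_k|^p\,dm:\ u_k\text{ Lipschitz},\ u_k\to u\text{ in }L^p\Big\}.
$$
For $\Omega$ open, $W^{1,p}_0(\Omega)$ is the closure in $W^{1,p}(X)$ of the Lipschitz functions with compact support in $\Omega$.

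**Theorem 1.**

(a) *If $u\in W^{1,p}(X)$, then $u^*\in W^{1,p}([0,\pi],\omega)$, $u^*$ is locally absolutely continuous in $(0,\pi)$, and*
$$
\int_0^\pi|(u^*)'|^p\,d\omega\le\int_X|\nabla u|_w^p\,dm .
$$

(b) *Let $\Omega$ be open with $r=R(\Omega)\in(0,\pi)$, and let $u\in W_0^{1,p}(\Omega)$. Then $|u|^*\in W^{1,p}([0,r],\omega)$, $|u|^*(r)=0$, and*
$$
\int_0^r\big|(|u|^*)'\big|^p\,d\omega\le\int_\Omega|\nabla u|_w^p\,dm .
$$

(c) *For such $\Omega$, the first Dirichlet $p$-eigenvalue is at least that of $([0,r],\omega)$ with the Dirichlet condition at $r$.*

For essentially non-branching $X$, part (b) is the main theorem of Mondino and Semola [MS, Theorem 1.4], and (c) is their Theorem 1.5. If $m(\Omega)=1$, the inequality in (b) still holds by (a), but no boundary value can be asserted: take $\Omega=X$ and $u\equiv1$.

We deduce Theorem 1 from the following form of the Lévy–Gromov inequality, which we also prove.

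**Theorem 2.** *If $A,B\subset X$ are nonempty Borel sets with $d(A,B)>0$, then*
$$
R(A)+R(B)+d(A,B)\le\pi .
$$

Let $A^\varepsilon$ be the open $\varepsilon$-neighbourhood of $A$. Taking $B=X\setminus A^\varepsilon$ gives the usual form
$$
m^+(A):=\liminf_{\varepsilon\downarrow0}\frac{m(A^\varepsilon)-m(A)}{\varepsilon}\ge h(R(A)). \tag{2}
$$

### Previous proofs

On smooth manifolds the results go back to Bérard–Meyer [BM] and Matei [Ma], and rest on Gromov's isoperimetric theorem [Gr]. The known non-smooth proofs have two stages.

*The isoperimetric inequality.* Cavalletti and Mondino proved (2) in [CM1], and its version for perimeters in [CM2]. They extend Klartag's needle decomposition [Kl]. This requires the structure theory of $L^1$ transport, disintegration along rays, curvature bounds on the rays, and essential non-branching.

*From sets to functions.* The proof in [MS] applies the BV coarea formula and differentiates the distribution function. It needs an approximation by functions with non-vanishing gradient, and a comparison of notions of gradient that rests on the doubling and Poincaré inequalities. There are three other approaches to compare with.

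- Nobili and Violo [NV] have the most general result I know of. Using a refined coarea formula, they treat arbitrary metric measure spaces with an isoperimetric inequality, as well as BV functions and equality cases. Their theorem for $K>0$ still assumes essential non-branching.
- Martín and Milman [MM] use truncation and majorization, assuming that slopes vanish almost everywhere on level sets.
- In $\mathbb R^n$, Bianchi, Gardner, Gronchi and Kiderlen [BGGK] start from enlargements of sets, as we do. They then use anisotropic Minkowski contents of subgraphs and geometric measure theory.

### What is new

1. **A shorter passage from sets to functions (Section 2).** It uses no perimeter, coarea formula, derivative of a distribution function or analysis of critical points. With the remark at its end, Section 2 alone proves the theorem of [MS] from the isoperimetric theorem on which [MS] also relies.
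2. **A direct proof of that isoperimetric theorem (Section 3).** It uses one application of the CD inequality, Kantorovich duality, and the Bonnet–Myers and Bishop–Gromov bounds.
3. **No non-branching hypothesis.** To my knowledge, Theorems 1 and 2 were previously known only under that hypothesis.

The separate rigidity theorems of [MS] for RCD spaces are not treated here.

Several ingredients are borrowed. Lemma 3 is classical; see [LL, Theorem 3.5]. Applying it to difference quotients is a familiar device for Steiner symmetrization. The dilation $u_\varepsilon$ below was used by Bobkov and Houdré [BH], and comparisons like (3) appear in [DMR]. Section 3 combines Gromov's idea of examining an extremal configuration with the doubling and penalization used for viscosity solutions [CIL].

## 2. From sets to functions

**Lemma 3.** *For $u,v\in L^p(m)$ we have $\|u^*-v^*\|_{L^p(\omega)}\le\|u-v\|_{L^p(m)}$.*

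*Proof.* By Tonelli's theorem,
$$
\int(u-v)_+^p\,dm=p(p-1)\iint_{\sigma<t}(t-\sigma)^{p-2}\,m\big(\{u\ge t\}\setminus\{v\ge\sigma\}\big)\,d\sigma\,dt .
$$
The measure in the integrand is at least $\big(m(\{u\ge t\})-m(\{v\ge\sigma\})\big)_+$. For $u^*,v^*$ and $\omega$ it equals this number, because their superlevel sets are nested intervals. Hence $\int(u^*-v^*)_+^p\,d\omega\le\int(u-v)_+^p\,dm$. Exchange $u$ and $v$, and add. ∎

### Proof of Theorem 1, given Theorem 2

**Lipschitz functions.** Let $u$ be $L$-Lipschitz. The space $X$ is compact (see (F1) below), so we may set
$$
u_\varepsilon(x)=\max\{u(y):d(x,y)\le\varepsilon\}.
$$
Then $0\le u_\varepsilon-u\le L\varepsilon$, and $\limsup_{\varepsilon\downarrow0}(u_\varepsilon-u)/\varepsilon\le|\nabla u|$ everywhere. We claim that
$$
u^*(s-\varepsilon)\le(u_\varepsilon)^*(s)\qquad\text{for }\varepsilon<s<\pi. \tag{3}
$$
Put $t=u^*(s-\varepsilon)$, $A=\{u\ge t\}$ and $B=\{u_\varepsilon<t\}$. By (1), $R(A)\ge s-\varepsilon>0$. If $m(B)>0$, then $d(A,B)\ge\varepsilon$ and Theorem 2 give $R(B)\le\pi-s$. This bound is trivial if $m(B)=0$. Therefore $R(\{u_\varepsilon\ge t\})\ge s$, which is (3).

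Since $(u_\varepsilon)^*\le u^*+L\varepsilon$, inequality (3) shows that $u^*$ is $L$-Lipschitz. By (3), the monotonicity of $u^*$ and Lemma 3,
$$
\int_\varepsilon^\pi\Big(\frac{u^*(s-\varepsilon)-u^*(s)}{\varepsilon}\Big)^p d\omega(s)
\le\int_0^\pi\Big|\frac{(u_\varepsilon)^*-u^*}{\varepsilon}\Big|^p d\omega
\le\int_X\Big(\frac{u_\varepsilon-u}{\varepsilon}\Big)^p dm .
$$
All the integrands are bounded by the constant $L^p$. Letting $\varepsilon\downarrow0$, with dominated convergence on the left and the reverse Fatou lemma on the right, we get
$$
\int_0^\pi|(u^*)'|^p\,d\omega\le\int_X|\nabla u|^p\,dm. \tag{4}
$$

**(a)** Choose Lipschitz functions $u_k\to u$ in $L^p$ with $\int|\nabla u_k|^p\,dm\to\int|\nabla u|_w^p\,dm$. The functions $u_k^*$ are Lipschitz, and they converge to $u^*$ in $L^p(\omega)$ by Lemma 3. By (4), $u^*\in W^{1,p}([0,\pi],\omega)$ with relaxed energy at most $\int|\nabla u|_w^p\,dm$.

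A subsequence of $(u_k^*)'$ converges weakly in $L^p(\omega)$. Since $h$ is locally bounded below in $(0,\pi)$, the limit is the distributional derivative of $u^*$, and it obeys the same bound. The monotone function $u^*$ is therefore locally absolutely continuous.

**(b)** Both $u$ and $|\nabla u|_w$ vanish almost everywhere outside $\Omega$, since this property passes to $W^{1,p}$ limits. Taking absolute values does not increase slopes, so it does not increase the relaxed energy. Apply (a) to $|u|$ and restrict to $[0,r]$. By (1), $|u|^*=0$ on $(r,\pi)$, and so $|u|^*(r)=0$ by continuity.

**(c)** Let $u\ge0$ be a nonzero Lipschitz function with compact support in $\Omega$. Then $u^*$ is Lipschitz, vanishes at $r$, and has the same $L^p$ norm as $u$. By (4) its Rayleigh quotient is no larger. Take the infimum over $u$. ∎

**Remark.** We used Theorem 2 only for sets of positive measure. For essentially non-branching spaces, that case also follows from (2) as proved in [CM1]. The function $\varrho(s)=R(A^s)$ is nondecreasing on $(0,d(A,B))$, with values in $[R(A),\pi-R(B)]\subset(0,\pi)$. Since $(A^s)^\varepsilon\subset A^{s+\varepsilon}$, inequality (2) gives $\varrho'\ge1$ wherever $\varrho'$ exists. Integrating gives $d(A,B)\le\pi-R(B)-R(A)$.

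## 3. Proof of Theorem 2

We use three standard facts. None of them requires non-branching.

**(F1) Bonnet–Myers and Bishop–Gromov** [St, Section 2]. The space $X$ is compact, $\operatorname{diam}X\le\pi$, and every open ball of radius $s\le\pi$ has measure at least $V(s)$.

**(F2) The definition of CD$(N-1,N)$** [St; MS, Section 2.1]. Let $\mu_0=\rho_0m$ and $\mu_1=\rho_1m$ be probability measures. There are a $d^2$-optimal dynamical plan from $\mu_0$ to $\mu_1$, with time marginals $\rho_tm$, and a $d^2$-optimal coupling $\gamma$, such that for $0<t<1$
$$
\int\rho_t^{1-1/N}dm\ge\int\Big[\tau_{1-t}(d(x,y))\,\rho_0(x)^{-1/N}+\tau_t(d(x,y))\,\rho_1(y)^{-1/N}\Big]d\gamma(x,y).
$$
Here $\tau_t(\theta)=t^{1/N}\big(\sin(t\theta)/\sin\theta\big)^{n/N}$ for $0<\theta<\pi$. Note that $\tau_t(\theta)/t$ extends to a smooth positive function on $[0,1]\times(0,\pi)$.

**(F3) Kantorovich duality** [Vi, Theorem 5.10]. Let the cost $c$ be $L$-Lipschitz in each variable. The least cost of a coupling of $\mu_0$ and $\mu_1$ equals the maximum of $\int f\,d\mu_0+\int g\,d\mu_1$ over $L$-Lipschitz functions with $f(x)+g(y)\le c(x,y)$.

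The plan is to maximize $R(A)+R(B)+d(A,B)$ over sets with slightly blurred boundaries. The first variation produces an optimal transport between the two boundary layers. If the maximum exceeded $\pi$, the region swept out by this transport would be so large that adding its initial part to $A$ would beat the maximum.

### Step 0. The extremal values

Let $S$ be the supremum of $R(A)+R(B)+d(A,B)$ over the pairs in Theorem 2, and suppose that $S>\pi$. Choose pairs $A_k,B_k$ with
$$
\big(R(A_k),R(B_k),d(A_k,B_k)\big)\to(a,b,\delta),\qquad a+b+\delta=S,\qquad b\le a.
$$
The two sets are disjoint, so $a+b\le\pi$. Each misses an open ball of radius $d(A_k,B_k)$, so (F1) gives $a+\delta\le\pi$ and $b+\delta\le\pi$. It follows that $a,b,\delta\in(0,\pi)$ and $0\le\pi-a-\delta<b\le\pi/2$. Hence
$$
\sin(a+\delta)<\sin b. \tag{5}
$$
We shall contradict (5). Set
$$
q=\frac{\delta\sin b}{\sin\delta\,\sin a},\qquad w(t)=1-t+qt .
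$$
The two boundary layers will have widths $\varepsilon$ and $q\varepsilon$. Below, $\varepsilon>0$ is small and $o(1)$ refers to $\varepsilon\to0$.

### Step 1. The blurred problem

Let $\mathcal K$ be the set of triples $(f,g,\ell)$ such that $f,g:X\to\mathbb R$ are $(\pi/\delta)$-Lipschitz, $\max f\ge0$, $\max g\ge0$, $\ell\ge\delta/2$, and
$$
\ell^2+2\delta\big(f(x)+g(y)\big)\le d(x,y)^2\qquad\text{for all }x,y\in X. \tag{6}
$$
These conditions bound $f$, $g$ and $\ell$, so $\mathcal K$ is compact by the Arzelà–Ascoli theorem.

Choose $U\in C^1(\mathbb R)$ with $U=0$ on $(-\infty,0]$, $U=1$ on $[1,\infty)$, and $0\le U'\le1+\varepsilon$. Define continuous functions on $\mathcal K$ by
$$
\alpha=V^{-1}\Big(\int U\big(\tfrac f\varepsilon\big)\,dm\Big),\qquad
\beta=V^{-1}\Big(\int U\big(\tfrac g{q\varepsilon}\big)\,dm\Big),
$$
$$
\Phi=\alpha+\beta+\ell-(\alpha-a)^2-(\beta-b)^2-(\ell-\delta)^2 .
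$$
The sets $A=\{f\ge0\}$ and $B=\{g\ge0\}$ are nonempty and satisfy
$$
R(A)\ge\alpha,\qquad R(B)\ge\beta,\qquad d(A,B)\ge\ell. \tag{7}
$$
Thus $\alpha+\beta+\ell\le S$ on $\mathcal K$.

For a lower bound, let $k=k(\varepsilon)\to\infty$ and take
$$
f=\varepsilon-\tfrac\pi\delta\,d(\cdot,A_k),\qquad g=q\varepsilon-\tfrac\pi\delta\,d(\cdot,B_k),\qquad \ell^2=d(A_k,B_k)^2-2\delta(1+q)\varepsilon .
$$
This triple lies in $\mathcal K$, because
$$
d(A_k,B_k)^2-d(x,y)^2\le2\pi\big(d(x,A_k)+d(y,B_k)\big).
$$
It has $\alpha\ge R(A_k)$, $\beta\ge R(B_k)$ and $\ell\to\delta$. Since $\alpha+\beta+\ell\le S$, it follows that $(\alpha,\beta,\ell)\to(a,b,\delta)$. So $\max_{\mathcal K}\Phi\ge S-o(1)$.

From now on $(f,g,\ell)$ is a maximizer of $\Phi$, and $A,B$ are its sets in (7). The quadratic penalty must be $o(1)$, so
$$
(\alpha,\beta,\ell)=(a,b,\delta)+o(1). \tag{8}
$$
In particular $\alpha,\beta\in(0,\pi)$, and the constraints $\max f\ge0$, $\max g\ge0$, $\ell\ge\delta/2$ hold strictly.

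### Step 2. The first variation

The derivatives of $\Phi$ with respect to $f$ and $g$ are the nonnegative measures
$$
\frac{1-2(\alpha-a)}{\varepsilon\,h(\alpha)}\,U'\big(\tfrac f\varepsilon\big)\,m
\qquad\text{and}\qquad
\frac{1-2(\beta-b)}{q\varepsilon\,h(\beta)}\,U'\big(\tfrac g{q\varepsilon}\big)\,m .
$$
For small $|s|$, we stay in $\mathcal K$ if we add $s$ to one of $f,g$ and replace $\ell$ by $\sqrt{\ell^2-2\delta s}$. Differentiating at $s=0$ shows that both measures have mass
$$
\big(1-2(\ell-\delta)\big)\,\delta/\ell=1+o(1).
$$
Divide them by this common mass. We obtain probability measures $\mu_0=\rho_0m$ and $\mu_1=\rho_1m$, concentrated on $\{0\le f\le\varepsilon\}$ and $\{0\le g\le q\varepsilon\}$ respectively, with
$$
\rho_0\le\frac{1+o(1)}{\varepsilon\,h(a)},\qquad \rho_1\le\frac{1+o(1)}{q\varepsilon\,h(b)}. \tag{9}
$$

Now let $\tilde f,\tilde g$ be any $(\pi/\delta)$-Lipschitz pair satisfying (6) with the same $\ell$. An initial part of the segment from $(f,g,\ell)$ to $(\tilde f,\tilde g,\ell)$ lies in $\mathcal K$. Hence
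$$
\int(\tilde f-f)\,d\mu_0+\int(\tilde g-g)\,d\mu_1\le0 .
$$
So $(f,g)$ solves the dual problem in (F3) for the cost $(d^2-\ell^2)/(2\delta)$, which is $(\pi/\delta)$-Lipschitz in each variable. This cost has the same optimal couplings as $d^2$. Consequently *every* $d^2$-optimal coupling of $\mu_0$ and $\mu_1$ is concentrated on the compact set
$$
C=\big\{(x,y):\ 0\le f(x)\le\varepsilon,\ \ 0\le g(y)\le q\varepsilon,\ \ \text{equality holds in (6)}\big\}.
$$
On $C$ we have $d(x,y)=\delta+o(1)$ uniformly.

### Step 3. The intermediate layers are large

For $0<t<1$ define the compact set
$$
M_t=\big\{z:\ d(x,z)=t\,d(x,y)\text{ and }d(z,y)=(1-t)\,d(x,y)\text{ for some }(x,y)\in C\big\}.
$$
Apply (F2) to $\mu_0$ and $\mu_1$. The measure $\rho_tm$ is concentrated on $M_t$, so $\int\rho_t^{1-1/N}dm\le m(M_t)^{1/N}$ by Hölder's inequality. With (9) this gives, uniformly in $t$,
$$
m(M_t)\ge(1-o(1))\,\varepsilon\,w(t)\,J(t), \tag{10}
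$$
where
$$
J(t)=\frac{\big[\tau_{1-t}(\delta)\,h(a)^{1/N}+\tau_t(\delta)\,(q\,h(b))^{1/N}\big]^N}{w(t)} .
$$
The function $J$ is smooth on $[0,1]$ and does not depend on $\varepsilon$.

### Step 4. The layers are disjoint

Put $M_0=A$ and $\eta=\varepsilon\delta/\ell^2$. We claim that for $0\le t<t'<1$,
$$
M_t\cap M_{t'}\ne\emptyset\quad\Longrightarrow\quad t'-t<\eta\,w(t). \tag{11}
$$
Let $z$ lie in both sets, with corresponding pairs $(x,y),(x',y')\in C$. If $t=0$, take $x=z$ and omit everything involving $y$.

Put $D=d(x,y')$. Then $D\ge\ell$ by (7), so $\delta\varepsilon\le\eta D^2$. Compare (6) at $(x,y')$ with the equalities at $(x,y)$ and $(x',y')$:
$$
d(x,y)^2\le D^2+2\delta\big(g(y)-g(y')\big)\le D^2+2\delta q\varepsilon\le D^2(1+q\eta)^2,
$$
$$
d(x',y')^2\le D^2+2\delta\big(f(x')-f(x)\big)\le D^2+2\delta\varepsilon\le D^2(1+\eta)^2 .
$$
The triangle inequality through $z$ now gives
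$$
D\le t\,D(1+q\eta)+(1-t')\,D(1+\eta).
$$
That is, $t'-t\le\eta\,(qt+1-t')<\eta\,w(t)$, which proves (11).

### Step 5. Enlarging $A$

Fix $T\in(0,1)$. Let $t_0=0$ and $t_{j+1}=t_j+\eta\,w(t_j)$, and set
$$
A'=\bigcup_{t_j\le T}M_{t_j}.
$$
By (11), this finite union is disjoint. Also $\varepsilon\,w(t_j)=(\ell^2/\delta)(t_{j+1}-t_j)$, so adding (10) over $0<t_j\le T$ gives a Riemann sum of mesh $O(\varepsilon)$. Using (7) and (8) for $M_0=A$, we obtain
$$
m(A')\ge V(a)+\delta\int_0^TJ(t)\,dt-o(1).
$$

Every point of $A'$ lies within $T\delta+o(1)$ of $A$. Hence $d(A',B)\ge(1-T)\delta-o(1)>0$. Since $R(B)\ge b-o(1)$, the definition of $S$ gives
$$
R(A')\le S-R(B)-d(A',B)\le a+T\delta+o(1).
$$
Combining the two bounds and letting $\varepsilon\to0$, we get
$$
\int_0^TJ(t)\,dt\le\frac{V(a+T\delta)-V(a)}{\delta}=\int_0^Th(a+t\delta)\,dt\qquad\text{for all }T\in(0,1).
$$
As $J(0)=h(a)$, this forces
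$$
\frac{J'(0)}{J(0)}\le\delta\,\frac{h'(a)}{h(a)}=n\delta\cot a. \tag{12}
$$

It remains to compute the left side. By the definitions of $\tau$ and $q$,
$$
\tau_{1-t}(\delta)=1-\frac{1+n\delta\cot\delta}{N}\,t+O(t^2),\qquad
\tau_t(\delta)\Big(\frac{q\,h(b)}{h(a)}\Big)^{1/N}=qt+O(t^2).
$$
Therefore
$$
\frac{J'(0)}{J(0)}=-(1+n\delta\cot\delta)+Nq-(q-1)=n\,(q-\delta\cot\delta).
$$
So (12) says that
$$
\frac{\delta\sin b}{\sin\delta\,\sin a}=q\le\delta(\cot a+\cot\delta)=\frac{\delta\sin(a+\delta)}{\sin\delta\,\sin a}.
$$
This contradicts (5). Hence $S\le\pi$, which proves Theorem 2 and completes the proof of Theorem 1. ∎
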